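\documentclass[11pt]{article}
\usepackage{amssymb, amsmath}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\head}[1]{\par\medskip\noindent{\bf #1}}
\newcommand{\qedbox}{\hfill$\Box$\par\medskip}
\title{The Spinorial Yamabe Invariant Need Not Be Attained}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
We prove that in every dimension $n\geq2$ there are closed spin manifolds,
not diffeomorphic to the sphere, on which
$$\inf_{\tilde g\in[g]}\lambda_1^+(D_{\tilde g})\,{\rm Vol}(M,\tilde g)^{1/n}$$
equals its value on the round sphere and is not attained. Here $D$ is the
Dirac operator. The spinorial analogue of the theorem of Aubin and Schoen is
therefore false. The simplest example is a long $S^1\times S^{n-1}$ with the
antiperiodic spin structure. On each surface of positive genus with an even
spin structure, the examples fill an open set of conformal structures.
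\newline
\\{\bf Keywords:} Dirac operator, spinorial Yamabe problem, Green function,
extremal metric.
\newline
\\{\bf MR (2020) Subject Classification:} 53C27, 58J50, 58J05
\end{abstract}

\section{Introduction}
Let $(M,g)$ be a closed connected manifold of dimension $n\geq 2$ with a fixed
spin structure. Let $\lambda_1^+$ and $\lambda_1^-$ be the positive and the
negative Dirac eigenvalue nearest to zero. The spinorial Yamabe invariants, or
B\"ar--Hijazi--Lott invariants, are
$$\lambda^\pm(M)=\inf_{\tilde g\in[g]}|\lambda_1^\pm(D_{\tilde g})|\,
{\rm Vol}(M,\tilde g)^{1/n}.$$
They are positive (\cite{Lott}, \cite{A1}). By the inequalities of Hijazi
\cite{Hi} and B\"ar \cite{Bar}, their value on the sphere is
$\Lambda_n=\frac n2|S^n|^{1/n}$. In general one has (\cite{A1}, \cite{AGHM})
$$\lambda^\pm(M)\leq\Lambda_n.\eqno(1.1)$$

Put $p=\frac{2n}{n-1}$ and $q=\frac{2n}{n+1}$. Then $\lambda^\pm(M)$ is also
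the infimum of the conformally invariant quotient
$$J^\pm(\psi)=\frac{\|D\psi\|_{L^q}^2}{\pm\int_M\ip{D\psi}{\psi}dV}$$
over the $W^{1,q}$ spinors with positive denominator (\cite{A2}). We call
$\lambda^\pm(M)$ {\it attained} if $J^\pm$ has a minimizer. By H\"older's
inequality, the eigenspinor of a minimizing metric is such a minimizer. If $D$
is invertible, a multiple of any minimizer solves
$$D\psi=\pm|\psi|^{p-2}\psi\eqno(1.2)$$
with $\int_M|\psi|^pdV=\lambda^\pm(M)^n$. Weak solutions of (1.2) are $C^1$
(\cite{Is}). The basic existence result is due to Ammann \cite{A2}.

\head{Theorem A} {\it If $\lambda^\pm(M)<\Lambda_n$, then $\lambda^\pm(M)$ is
attained.}
\medskip

For the scalar Yamabe problem, Aubin and Schoen showed that the corresponding
strict inequality fails only on the conformal sphere. Theorem A leads to the
same question for spinors (see \cite{A2}, \cite{AGHM}, \cite{AHM}).

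\head{Open problem:} {\it Suppose that $(M,g)$ is not conformal to the round
sphere. Is (1.1) strict, at least for one of the two signs? Is the invariant
attained?}
\medskip

For conformally flat manifolds with invertible $D$, Ammann, Humbert and Morel
\cite{AHM} obtained strictness for one sign whenever the constant term of the
Green function, the mass endomorphism, is nonzero. This term can vanish, and on
surfaces it always does. Ammann and Humbert (\cite{AH1}, \cite{AH2}) studied
manifolds with thin handles. They showed in particular that on a surface with
an even spin structure the supremum of $\lambda^+$ over all conformal classes
is $\Lambda_2=2\sqrt\pi$. Karpukhin, M\'etras and Polterovich \cite{KMP}
computed $\lambda^+$ on a family of tori where (1.1) is strict, and conjectured
equality on certain other tori. Martynyuk \cite{Ma} has recently studied the
existence problem for higher eigenvalues on surfaces. To our knowledge, equality
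in (1.1) has not been proved for any manifold other than the sphere.

We shall answer both questions in the negative, in every dimension.

Our criterion for attainment parallels an idea of Y. Li \cite{Li}. He considered a
Moser--Trudinger functional in which the usual correction to the concentration
level is absent. By building the test functions from the exact Green function,
he made every error smaller than the next correction, which is the integral of
a power of the Green function over the whole manifold. We argue similarly when
the mass endomorphism vanishes. The next correction is then the integral of the
$p$-th power of the Green function. Unlike Li's integral it must be
renormalized, and it can be negative. This happens on some long tori, which
suggests the following examples.

Fix $k\geq1$, $\theta_0\in[0,\pi)$, and a compact set of configurations of $2k$
distinct points $\xi_1^\pm,\dots,\xi_k^\pm\in S^n$. If $n\geq3$, we require the
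points to lie on one circle. Let $g_i$ be a M\"obius map with fixed points
$\xi_i^\pm$ which is conjugate to
$$x\mapsto e^{L_i+\sqrt{-1}\,\theta_i}x,\qquad L\leq L_i\leq L+1,\quad
|\theta_i|\leq\theta_0,$$
where $\theta_i=0$ if $n\geq3$. For large $L$, the $g_i$ freely generate a
Schottky group $\Gamma$. If $\Omega\subset S^n$ is its domain of discontinuity,
then $M_\Gamma=\Omega/\Gamma$ is a conformally flat connected sum of $k$ copies
of $S^1\times S^{n-1}$.

Each $g_i$ has two lifts to the spinors of $S^n$. One is reached from the
identity along the path $x\mapsto e^{t(L_i+\sqrt{-1}\,\theta_i)}x$,
$0\leq t\leq1$. We give $M_\Gamma$ the spin structure defined by taking the
{\it other} lift of every $g_i$. For $k=1$ and $\theta_1=0$, we get the product
$S^1(L_1)\times S^{n-1}$, with spinors antiperiodic along the circle.

\head{Theorem 1.1:} {\it If $L$ is large enough, then $D$ is invertible on
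$M_\Gamma$, and every nonzero solution of (1.2) on $M_\Gamma$, with either sign,
satisfies $\int_{M_\Gamma}|\psi|^pdV>\Lambda_n^n$.}
\medskip

We next define the renormalized integral. Let $D$ be invertible on $M$, and let
$g$ be flat near a point $P$. An inversion at $P$ gives a conformal metric on
$N=M\setminus\{P\}$ whose end is a Euclidean region $\{|y|\geq r_0\}$. Write
$N_r=N\setminus\{|y|>r\}$. For a constant unit spinor $\Phi$ on the end, the
Green function with pole $P$ becomes the spinor $\Psi$ on $N$ with $D\Psi=0$ and
$\Psi\rightarrow\Phi$ at infinity. The mass term is the term of order
$|y|^{1-n}$ in $\Psi$, so it vanishes exactly when
$$\Psi=\Phi+O(|y|^{-n}).\eqno(1.3)$$
In that case we set
$${\cal V}=\lim_{r\rightarrow\infty}\Big(\int_{N_r}|\Psi|^pdV-|B_r|\Big),
\eqno(1.4)$$
where $B_r$ is the Euclidean ball of radius $r$.

\head{Theorem 1.2:} {\it Under (1.3), the limit (1.4) exists, and
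${\cal V}>0$ implies $\lambda^\pm(M)<\Lambda_n$ for both signs.

Let $T_\tau=\mathbb{C}/(\mathbb{Z}+\tau\mathbb{Z})$, ${\rm Im}\,\tau>0$, with
spinors antiperiodic along $1$ and $\tau$. On $T_\tau$ condition (1.3) holds,
and}
$${\cal V}=|\kappa|^2\,{\rm Im}\,\tau-2\pi\,{\rm Re}\,\kappa,\qquad
\kappa=4\pi^2\,\frac{\sum_{m\in\mathbb{Z}}m^2e^{\pi im^2\tau}}
{\sum_{m\in\mathbb{Z}}e^{\pi im^2\tau}}.\eqno(1.5)$$

Theorem 1.1, Theorem A and (1.1) show that $\lambda^\pm(M_\Gamma)=\Lambda_n$
and that neither invariant is attained. For $n=2$, the fixed points and
multipliers of the $g_i$, modulo conjugation, are local coordinates on
Teichm\"uller space. The spin structure of $M_\Gamma$ is even because $D$ is
invertible, and any two even spin structures on a surface differ by a
diffeomorphism. If $k=1$, then $M_\Gamma=T_\tau$ with
$L_1+i\theta_1=-2\pi i\tau$. Finally, (1.5) gives
$${\cal V}=-16\pi^3e^{-\pi{\rm Im}\,\tau}\big(\cos(\pi\,{\rm Re}\,\tau)+o(1)\big)
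\quad\mbox{as }{\rm Im}\,\tau\rightarrow\infty.$$
Together these facts give our main result.

\head{Main Theorem:} {\it

a) For all $n\geq2$ and $k\geq1$, the connected sum of $k$ copies of
$S^1\times S^{n-1}$ has a conformal class and a spin structure for which
$\lambda^+=\lambda^-=\Lambda_n$, and neither invariant is attained.

b) On a closed oriented surface of positive genus with any even spin structure,
the same holds on a nonempty open subset of Teichm\"uller space. Every metric in
these conformal classes satisfies $\lambda^2\,{\rm Area}>4\pi$ for every Dirac
eigenvalue $\lambda$.

c) Fix ${\rm Re}\,\tau\in[-1,1]$ and let ${\rm Im}\,\tau$ be large. Then
$\lambda^\pm(T_\tau)$ is attained if $|{\rm Re}\,\tau|>\frac12$, and is not
attained if $|{\rm Re}\,\tau|<\frac12$.}
\medskip

Part c) shows that the restriction $\theta_0<\pi$ cannot be replaced by a larger
bound. Our lower bound for $L$ comes from compactness and is not explicit. We do
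not treat odd spin structures, such as the trivial one on a torus.

\section{The proof of Theorem 1.1}
Reversing the sign of Clifford multiplication changes $D$ into $-D$ and
preserves all our hypotheses. In this section and the next we therefore consider
only the sign $+$.

We write $\ip{\cdot}{\cdot}$ for the real part of the Hermitian product, and
$F(\psi)=|\psi|^{p-2}\psi$. Vectors satisfy $v\cdot v=-|v|^2$. Vectors and
bivectors act skew-symmetrically on spinors. On $\R^n$ the fundamental solution
of $D$ is $G(x)=-\omega^{-1}|x|^{-n}x\,\cdot$, where $\omega=|S^{n-1}|$. The
equality $\lambda^+(S^n)=\Lambda_n$ reads
$$\int_{\R^n}\ip{G*f}{f}\,dx\leq\Lambda_n^{-1}\|f\|_q^2.\eqno(2.1)$$
Hence a nonzero solution $U\in L^p(\R^n)$ of $DU=F(U)$ has
$\int|U|^p\geq\Lambda_n^n$. By the theorem of Borrelli, Malchiodi and Wu
\cite{BMW}, equality holds exactly when $U$ is obtained by a translation and a
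dilation from
$$U_\Phi(x)=\Big(1+\frac{|x|^2}{n^2}\Big)^{-n/2}\Big(\Phi-\frac xn\cdot\Phi\Big),
\qquad|\Phi|=1.\eqno(2.2)$$
For each such $U$ there is a positive continuous function $H$ with
$$\ip{u\cdot U(b)}{U(a)}=H(a)H(b)\ip{u}{b-a},
\quad\mbox{if $n=2$ or $u$ is parallel to $b-a$.}\eqno(2.3)$$
To see this for $U_\Phi$, expand the Clifford product
$(1+\frac an)u(1-\frac bn)$. Its scalar part is $\ip{u}{b-a}/n$. Its parts of
degree one and two are skew-symmetric. Its part of degree three is a multiple of
$a\wedge u\wedge(b-a)=0$.

We now describe the action of $\Gamma$. Conjugating $\Gamma$ and its lift does
not change $M_\Gamma$. Suppose that $\infty\in\Omega$. Then each $\gamma\neq1$
has the form
$$\gamma(x)=b_\gamma+\rho_\gamma^2\,O_\gamma\frac{x-a_\gamma}{|x-a_\gamma|^2},
\qquad|\gamma'(x)|=\frac{\rho_\gamma^2}{|x-a_\gamma|^2},$$
where $O_\gamma$ is orthogonal, $\det O_\gamma=-1$, $b_\gamma=a_{\gamma^{-1}}$
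and $\rho_\gamma=\rho_{\gamma^{-1}}$.

For our groups, $O_\gamma$ is the reflection along a unit vector $u_\gamma$,
which is parallel to $b_\gamma-a_\gamma$ if $n\geq3$. For $n=2$ this is
automatic. For $n\geq3$, the group lies in the copy of $PSL_2(\R)$ determined by
the circle through the $\xi_i^\pm$. Thus every $\gamma\neq1$ is conjugate to a
pure dilation $x\mapsto e^\ell x$, and is determined by $\ell$ and its ordered
fixed points. The displayed map, with $O$ the reflection along $b-a$ and
$|b-a|=2\rho\cosh(\ell/2)$, realizes any such data.

Composing the Kelvin transform with this reflection, we find that the lift of
$\gamma$ acts by
$$\gamma^*\psi(x)=\rho_\gamma^{n-1}\frac{x-a_\gamma}{|x-a_\gamma|^n}\cdot
u_\gamma\cdot\psi(\gamma x),\qquad
D\gamma^*\psi=|\gamma'|\,\gamma^*D\psi.\eqno(2.4)$$
The choice of lift fixes the sign of $u_\gamma$. If $\gamma$ is conjugate to
$g_i^{\pm1}$, our choice gives
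$$\ip{u_\gamma}{b_\gamma-a_\gamma}=2\rho_\gamma\cosh\frac{L_i}2\,
\cos\frac{\theta_i}2>0.\eqno(2.5)$$
Indeed, identify a plane through $a,b$ and $a+u$ with $\mathbb{C}$, so that
$u=1$. There $\gamma(z)=b-\rho^2/(z-a)$. The fixed points are
$a+\rho\zeta^{\pm1}$, where $\zeta+\zeta^{-1}=(b-a)/\rho$ and
$\zeta^2=e^{L_i+\sqrt{-1}\,\theta_i}$. At $a+\rho\zeta$, the Clifford factor in
(2.4) has scalar part a positive multiple of $-{\rm Re}\,\zeta$. For our lift
this scalar part is a positive multiple of $-\cos(\theta_i/2)$. So
${\rm Re}\,\zeta>0$, and (2.5) follows.

Let
$$A=\{x\in\R^n:|x-a_\gamma|\geq\rho_\gamma\mbox{ for all }\gamma\neq1\},
\qquad\delta_\gamma={\rm dist}(a_\gamma,A)\geq\rho_\gamma.$$
This is the Ford fundamental domain. The set $A\cup\{\infty\}$ is compact in
$\Omega$, since $\sup_\gamma|\gamma'(x)|=\infty$ at each limit point of a
Schottky group. Spinors on $M_\Gamma$ are spinors on $\Omega$ with
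$\gamma^*\psi=\psi$, and conformally invariant integrals can be computed on $A$.

Below, $|\gamma|$ is the word length. Constants are independent of $L$ and of
the conjugation, and $o(1)$ refers to $L\rightarrow\infty$. The first lemma
describes $\Gamma$ as seen from a bubble of any position and size.

\head{Lemma 2.1} {\it Let $L$ be large. Every conjugate of $\Gamma$ can be
conjugated further by a rotation of $S^n$ so that $\infty\in\Omega$ and the
following holds. After conjugating all generators by one element of the group,
there is $\epsilon\in(0,1]$ such that, with $\rho=\epsilon e^{-L/2}$:

i) the points $a_\gamma$ lie in a fixed ball, within $o(1)$ of a set of at most
$4k$ points, and $|a_\gamma-b_\gamma|\leq C\epsilon$;

ii) $C^{-1}\rho\leq\max_{|\gamma|=1}\rho_\gamma\leq C\rho$, and
$\sum_{|\gamma|\geq2}(\rho_\gamma/\rho)^{1/2}=o(1)$;

iii) for each $\sigma>0$, we have
$\sum_{\gamma\neq1}(\rho_\gamma/\delta_\gamma)^\sigma\leq C$ once $L$ is large
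in terms of $\sigma$.}

\head{Proof:} Let $\Gamma$ act on hyperbolic space $\mathbb{H}^{n+1}$. Choosing
a conjugate up to rotation amounts to choosing the point $o$ which becomes
$(0,1)$ in the upper half-space model.

Let $o_0$ be the centre of the original ball model, and let ${\cal T}$ be the
union of the $\Gamma$-translates of the segments $[o_0,g_io_0]$. These edges have
length $L+O(1)$. The angles between them are bounded below, because the
$\xi_i^\pm$ are uniformly separated. We use two standard facts of hyperbolic
geometry (see \cite{CDP}). First, for large $L$, ${\cal T}$ is a tree. An arc in
it stays within $C$ of the geodesic joining its ends, and exceeds that geodesic
in length by at most $C$ per vertex. In particular ${\cal T}$ is uniformly
quasiconvex. Second, let $o'$ be a point of ${\cal T}$ nearest to $o$, and put
$s=d(o,o')$. If $d(o',\gamma o')$ is large, then the path
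$o,o',\gamma o',\gamma o$ stays within $C$ of $[o,\gamma o]$, and
$$d(o,\gamma o)=2s+d(o',\gamma o')+O(1).\eqno(2.6)$$

Replace $o_0$ by a suitable vertex, and conjugate the generators accordingly. We
may then assume that $o'$ lies on a half-edge at $o_0$. For $|\gamma|=m$,
counting edges gives
$$(m-1)L-Cm\leq d(o',\gamma o')\leq(m+1)L+Cm.\eqno(2.7)$$
Words of length $m\leq2$ are cyclically reduced, so for them
$d(o',\gamma o')\geq mL-C$. For the generator whose edge contains $o'$, this
distance is $L+O(1)$. In particular (2.6) applies to all $\gamma\neq1$.

Put $\epsilon=e^{-s}$. Every geodesic $[o,\gamma o]$ passes within $C$ of $o'$,
so their directions at $o$ lie in a set of diameter $C\epsilon$. If
$|\gamma|\geq2$ and $\gamma$ begins with the letter $g$, the geodesic also passes
within $C$ of $go_0$, and $d(o,go_0)\geq L/2-C$. Hence all the directions lie
within $o(1)$ of at most $4k$ points. Rotate so that $\infty$ makes an angle at
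least $c>0$ with all of them.

The angle at $\gamma o$ between $o$ and $\gamma(\infty)$ is now at least $c$.
Thus, seen from $o$, the point $b_\gamma=\gamma(\infty)$ is within
$Ce^{-d(o,\gamma o)}$ of the direction of $\gamma o$. This proves i).

The point $\gamma o$ lies in a bounded part of the half-space, at height
$\rho_\gamma^2/(1+|a_\gamma|^2)$. So $\rho_\gamma$ is comparable to
$e^{-d(o,\gamma o)/2}$. We get the first part of ii), the bound
$\rho_\gamma\leq C\rho e^{-L/2}$ for $m=2$, and
$$e^{-mL/2-Cm}\leq\rho_\gamma/\rho\leq e^{-(m-2)L/2+Cm}.\eqno(2.8)$$
There are at most $(2k)^m$ words of length $m$, so ii) follows.

For iii), let $m\geq6$. Write $\gamma=\alpha\beta$ as a reduced product whose
factors differ in length by at most one. By (2.8), both
$\rho_\gamma/\rho_\alpha$ and $\rho_\gamma/\rho_\beta$ are at most $e^{-mL/30}$.
The chain rule gives $|\gamma'(a_\beta)|=\rho_\alpha^2/\rho_\beta^2$, that is,
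$$|a_\gamma-a_\beta|=\rho_\beta\rho_\gamma/\rho_\alpha\leq\rho_\beta/2.$$
Hence $\delta_\gamma\geq\rho_\beta/2$ and
$\rho_\gamma/\delta_\gamma\leq2e^{-mL/30}$. Each of the boundedly many shorter
words contributes at most $1$ to the sum. This proves iii). \qedbox

We call a conjugate as in Lemma 2.1 {\it normalized}. For such a group, the Green
operator of $M_\Gamma$ is a Poincar\'e series with uniform bounds.

\head{Lemma 2.2} {\it Let $\Gamma$ be normalized and $L$ large. Then $D$ is
invertible on $M_\Gamma$. Let $f\in L^q(\R^n)$ vanish outside $A$, and put
$\psi_0=G*f$. The spinor on $M_\Gamma$ with $D\psi=f$ on $A$ is
$\psi=\sum_{\gamma\in\Gamma}\gamma^*\psi_0$. For $p\leq t\leq\infty$ and $L$
large in terms of $t$,}
$$\|\psi\|_{L^t(A)}\leq C\|\psi_0\|_{L^t(\R^n)}.\eqno(2.9)$$

\head{Proof:} On $A$ we have $|\gamma'|\leq1$, and $\gamma A$ lies in the closed
ball $B(b_\gamma,\rho_\gamma)$. The spinor $\psi_0$ is harmonic in
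$B(b_\gamma,\delta_{\gamma^{-1}})$, so $|\psi_0|^t$ is subharmonic there. For
$p\leq t<\infty$ we have $t(n-1)/2\geq n$, and therefore
$$\int_A|\gamma^*\psi_0|^t\leq\int_{B(b_\gamma,\rho_\gamma)}|\psi_0|^t\leq
\Big(\frac{\rho_{\gamma^{-1}}}{\delta_{\gamma^{-1}}}\Big)^n\int_{\R^n}|\psi_0|^t.$$
Also $|\gamma^*\psi_0|\leq(\rho_\gamma/\delta_\gamma)^{n-1}\|\psi_0\|_\infty$ on
$A$. By iii), the series satisfies (2.9).

Since $\|\psi_0\|_p\leq C\|f\|_q$, the series defines an $L^p$ spinor on
$M_\Gamma$. By (2.4) it solves $D\psi=f$ away from the image of $\infty$. A point
is removable for $L^p$ solutions, because $q<n$ and so points have zero
$q$-capacity. Thus $D$ is onto. Being self-adjoint, it is invertible. \qedbox

Now suppose that Theorem 1.1 fails. Then there are groups with
$L\rightarrow\infty$ and nonzero solutions of $D\psi=F(\psi)$ with
$$E=\int_{M_\Gamma}|\psi|^pdV\leq\Lambda_n^n.$$
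We omit the index of the sequence and pass to subsequences freely. In any
normalized position, put $f=F(\psi)1_A$, $\psi_0=G*f$ and
$$I_\gamma=\int_A\ip{\gamma^*\psi_0}{f}\,dx.$$
By Lemma 2.2, $E=\int\ip{\psi_0}{f}+\sum_{\gamma\neq1}I_\gamma$. By (2.1), the
first term is at most $\Lambda_n^{-1}E^{1+1/n}\leq E$. Hence
$$\sum_{\gamma\neq1}I_\gamma\geq0.\eqno(2.10)$$
We shall find a normalized position in which this sum is negative.

\head{Step 1. Convergence to a bubble.} Start from any normalized position. By
(2.9),
$$\|\psi\|_{L^p(A)}\leq C\|\psi_0\|_p\leq C\|f\|_q=C\|\psi\|_{L^p(A)}^{p-1}.$$
So $\|\psi_0\|_p\geq c>0$, while $\|\nabla\psi_0\|_q\leq C$ by the
Calder\'on--Zygmund inequality. A sequence with these two properties has a
nonzero weak limit after suitable translations and dilations (P.-L. Lions; see
\cite{So}). The same is then true of $f=D\psi_0$ in $L^q$.

Apply these maps, followed by the rotations of Lemma 2.1, which we may assume to
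converge. Call the transformed sources $\tilde f$. They have a nonzero weak
limit, and $|\tilde f|\leq|\psi|^{p-1}$ for the transformed solutions $\psi$.
From now on $A,f,\psi_0,\epsilon,\rho$ refer to this new normalized position.

By i) and ii), there is a finite set $Z$ such that each compact subset of
$\R^n\setminus Z$ eventually lies in $A$. Elliptic estimates bound $\psi$ in
$W^{1,q}_{loc}(\R^n\setminus Z)$. Thus $\psi\rightarrow U$ almost everywhere,
where $\int|U|^p\leq\Lambda_n^n$ and $DU=F(U)$ off $Z$, hence on $\R^n$. If $U$
were zero, $\tilde f$ would tend to zero almost everywhere, and so weakly.
Therefore $U\neq0$ and $\int|U|^p=\Lambda_n^n$. It follows that $U$ satisfies
(2.3), and that
$$\psi1_A\rightarrow U\mbox{ in }L^p,\qquad f\rightarrow F(U)\mbox{ in }L^q,
\qquad\psi_0\rightarrow U\mbox{ in }L^p.\eqno(2.11)$$

\head{Step 2. A uniform bound.} We use the argument of Brezis and Kato \cite{BK}.
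Let $t=2n(p-1)$ and $1/r=1/t+1/n$, so that $q<r<n$. Each $\|\psi\|_{L^t(A)}$ is
finite, because $\psi$ is continuous on $M_\Gamma$. Split $f$ at the level
$|\psi|=K$. By (2.9), the Hardy--Littlewood--Sobolev inequality and H\"older's
inequality,
$$\|\psi\|_{L^t(A)}\leq C\|f\|_r\leq
C\Big(\int_{A\cap\{|\psi|>K\}}|\psi|^p\Big)^{1/n}\|\psi\|_{L^t(A)}+C_K.$$
By (2.11), the first term on the right can be absorbed for a fixed large $K$. So
$f$ is bounded in $L^q\cap L^{2n}$. Hence $\psi_0$ is bounded in $L^\infty$ and
in $C^{0,1/2}(\R^n)$, and $\psi_0\rightarrow U$ locally uniformly. By (2.9) with
$t=\infty$, both $\psi1_A$ and $f$ are uniformly bounded.

\head{Step 3. Increments of $\psi_0$.} The size of $\epsilon$ is not controlled
by $L$, so we need an estimate valid at all scales. Write $f=F(\psi_0)+f_1$. On
$A$ we have $|f_1|\leq C|\psi-\psi_0|$. Outside $A$ we have $|f_1|\leq C$, and
$|x-a_\gamma|<\rho_\gamma$ for some $\gamma$. In both cases
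$$|f_1(x)|\leq C\sum_{\gamma\neq1}
\min\Big\{1,\frac{\rho_\gamma}{|x-a_\gamma|}\Big\}^{n-1}.$$
By ii), $\|f_1\|_{2n}\leq C\sum\rho_\gamma^{1/2}\leq C\rho^{1/2}$. The
Calder\'on--Zygmund and Morrey inequalities then bound the $C^{0,1/2}$ seminorm
of $G*f_1$ by $C\rho^{1/2}$.

The other part $F(\psi_0)$ is bounded in $C^{0,1/2}$ and tends to $F(U)$ in
$L^q$. By Schauder estimates, $G*F(\psi_0)\rightarrow U$ in $C^1_{loc}$. Thus,
for $x,y$ in a fixed ball,
$$|(\psi_0-U)(x)-(\psi_0-U)(y)|\leq o(1)|x-y|+C\rho^{1/2}|x-y|^{1/2}.
\eqno(2.12)$$

\head{Step 4. The sign of the correction.} For $x\in A$ we have
$|\gamma x-b_\gamma|\leq\rho_\gamma\leq C\rho$. So (2.12) gives
$\psi_0(\gamma x)=\psi_0(b_\gamma)+O(\rho)$. Moreover,
$$\int_A\frac{|f(x)|}{|x-a_\gamma|^{n-1}}dx\leq C,\qquad
\int_A\frac{x-a_\gamma}{|x-a_\gamma|^n}\cdot f(x)\,dx=\omega\,\psi_0(a_\gamma).$$
Inserting (2.4) in $I_\gamma$ and using skew-symmetry, we get
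$$I_\gamma=-\omega\rho_\gamma^{n-1}
\big(\ip{u_\gamma\cdot\psi_0(b_\gamma)}{\psi_0(a_\gamma)}+O(\rho)\big).$$
Since $\ip{u_\gamma\cdot\varphi}{\varphi}=0$ for every spinor $\varphi$, we may
replace $\psi_0(b_\gamma)$ here by $\psi_0(b_\gamma)-\psi_0(a_\gamma)$. Recall
that $|b_\gamma-a_\gamma|\leq C\epsilon$ and $\rho=o(\epsilon)$. By (2.12), this
difference equals $U(b_\gamma)-U(a_\gamma)+o(\epsilon)$, and in particular it is
$O(\epsilon)$. Also $\psi_0(a_\gamma)=U(a_\gamma)+o(1)$. Hence (2.3) gives,
uniformly in $\gamma$,
$$I_\gamma=-\omega\rho_\gamma^{n-1}\big(H(a_\gamma)H(b_\gamma)
\ip{u_\gamma}{b_\gamma-a_\gamma}+o(\epsilon)\big).\eqno(2.13)$$

By i) and ii), all the error terms and all the words of length at least two
contribute $o(\rho^{n-1}\epsilon)$ in total. For $|\gamma|=1$, the main term is
negative by (2.5). For one generator we have $\rho_\gamma\geq\rho/C$, and then
$\ip{u_\gamma}{b_\gamma-a_\gamma}\geq C^{-1}\epsilon\cos(\theta_0/2)$.
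Consequently
$$\sum_{\gamma\neq1}I_\gamma\leq-c\rho^{n-1}\epsilon+o(\rho^{n-1}\epsilon)<0.$$
This contradicts (2.10), and Theorem 1.1 is proved. \qedbox

\section{The proof of Theorem 1.2}
On the end of $N$, put $W_0=-\frac1ny\cdot\Phi$ and $\nu=y/|y|$. Then
$DW_0=\Phi$, and the bubble (2.2) satisfies $U_\Phi=\Phi+W_0+O(|y|^2)$ near the
origin. We shall replace $\Phi$ by the Green function $\Psi$, and $W_0$ by the
spinor $W$ of the next lemma. As in \cite{Li}, the contribution of the rest of
the manifold is then computed by a flux identity.

\head{Lemma 3.1} {\it Assume (1.3). Then the limit (1.4) exists, and for
$r>r_0$,
$$\int_{|y|=r}\ip{\nu\cdot(\Psi-\Phi)}{\Phi}=
\int_{|y|=r}\ip{\nu\cdot(\Psi-\Phi)}{W_0}=0.\eqno(3.1)$$
There is a $C^1$ spinor $W$ on $N$ with $DW=F(\Psi)$ and
$W=W_0+O(|y|^{1-n}\log|y|)$. It satisfies}
$$\lim_{r\rightarrow\infty}\int_{|y|=r}\ip{\nu\cdot(W-W_0)}{\Phi}={\cal V}.
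\eqno(3.2)$$

\head{Proof:} The components of $\Psi-\Phi$ are harmonic and $O(|y|^{-n})$, so
their spherical means vanish. Since
$$|\Psi|^p=1+p\ip{\Psi-\Phi}{\Phi}+O(|y|^{-2n}),$$
the limit (1.4) exists. The second integral in (3.1) vanishes because
$\nu\cdot W_0=\frac rn\Phi$. The first is independent of $r$ by Green's formula,
and it is $O(1/r)$, so it vanishes too.

Let $\chi$ be a cut-off function supported in the end and equal to $1$ near
infinity. Then $F(\Psi)-D(\chi W_0)=O(|y|^{-n})$. Transferred conformally to $M$,
this source is $O(d^{-1})$, where $d={\rm dist}(\cdot,P)$. The Green kernel of
$M$ is $O({\rm dist}^{1-n})$, so the corresponding solution is $O(|\log d|)$ near
$P$. On $N$ it becomes $O(|y|^{1-n}\log|y|)$. Adding $\chi W_0$ gives $W$.

Finally, since $D\Psi=0$, Green's formula yields
$$\int_{N_r}|\Psi|^p=\int_{|y|=r}\ip{\nu\cdot W}{\Psi}
=|B_r|+\int_{|y|=r}\ip{\nu\cdot(W-W_0)}{\Phi}+O(r^{-n}\log r).$$
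This proves (3.2). \qedbox

We now construct the test spinors. Write $U=U_\Phi$, multiply the metric of $N$
by $\epsilon^2$, and use $z=\epsilon y$ as the coordinate on the end. Let
$\eta(z)$ be a cut-off function equal to $1$ for $|z|\leq1$ and to $0$ for
$|z|\geq2$, extended by $1$ to the rest of $N$. Set
$$\psi_\epsilon=\chi\,U(\epsilon y)+
\eta\,\big(\Psi+\epsilon W-\chi(\Phi+\epsilon W_0)\big).\eqno(3.3)$$
Near $P$ this is the bubble, so it defines a $C^1$ spinor on $M$.

\head{Remark 3.1:} On the sphere we have $\Psi=\Phi$ and $W=W_0$, and (3.3) is
exactly the extremal $U$.
\medskip

We compare the values at $\psi_\epsilon$ and at $U$ of
$$I(\psi)=(n+1)\int|D\psi|^q-n\int\ip{D\psi}{\psi}.$$
Note that $I(U)=\Lambda_n^n$. Fix a large $r$. On $N_r$ we have
$\psi_\epsilon=\Psi+\epsilon W+O(\epsilon^2)$ in the $C^1$ norm of the unscaled
metric. In the scaled metric, therefore, $D\psi_\epsilon=F(\Psi)+O(\epsilon)$. The
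contribution of $N_r$ to $I(\psi_\epsilon)$, minus that of
$\{|z|\leq\epsilon r\}$ to $I(U)$, is
$$\epsilon^n\Big(\int_{N_r}|\Psi|^p-|B_r|\Big)+O_r(\epsilon^{n+1}).\eqno(3.4)$$

For $|y|\geq r$ we have $\psi_\epsilon=U+\varphi$, where
$\varphi=\eta\,(\Psi-\Phi+\epsilon(W-W_0))$. On the support of $\eta$ we have
$\epsilon|y|\leq2$ and $|DU|\geq c$. By (1.3) and Lemma 3.1,
$$|\varphi|+|D_z\varphi|\leq C|y|^{-n}\log|y|.\eqno(3.5)$$
So in the Taylor expansion of $I$ on this region, the remainder after the linear
term is $O(\epsilon^nr^{-n}\log^2r)$. Since $|DU|^{q-2}DU=U$ and $(n+1)q=2n$, the
linear term is
$$n\int_{|z|>\epsilon r}\big(\ip{D\varphi}{U}-\ip{\varphi}{DU}\big)dz
=-n\epsilon^{n-1}\int_{|y|=r}
\ip{\nu\cdot\varphi}{\Phi+\epsilon W_0+O_r(\epsilon^2)}.$$
By (3.1), it equals
$$-n\epsilon^n\int_{|y|=r}\ip{\nu\cdot(W-W_0)}{\Phi}+O_r(\epsilon^{n+1}).
\eqno(3.6)$$
Add (3.4) and (3.6), and divide by $\epsilon^n$. Letting first
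$\epsilon\rightarrow0$ and then $r\rightarrow\infty$, we obtain from (3.2)
$$I(\psi_\epsilon)=\Lambda_n^n-(n-1){\cal V}\epsilon^n+o(\epsilon^n).$$

By (3.5), both $X=\int|D\psi_\epsilon|^q$ and
$Y=\int\ip{D\psi_\epsilon}{\psi_\epsilon}$ equal
$\Lambda_n^n+O(\epsilon^n\log^2\epsilon)$. Hence
$$J^+(\psi_\epsilon)^n=\frac{X^{n+1}}{Y^n}=(n+1)X-nY+o(\epsilon^n)
=\Lambda_n^n-(n-1){\cal V}\epsilon^n+o(\epsilon^n).\eqno(3.7)$$
If ${\cal V}>0$, this gives $\lambda^+(M)<\Lambda_n$.

It remains to treat $T_\tau$, where $D$ is invertible by Fourier series. We now
write $z$ for the coordinate on the torus, and take $P=0$ and $y=1/z$. Let $\wp$
and $\zeta$ be the Weierstrass functions, let $\eta_1,\eta_2$ be the increments
of $\zeta$ along $1,\tau$, and put $e_*=\wp(\frac{1+\tau}2)$.

The function $S=\sqrt{\wp-e_*}=1/z+O(z)$ is meromorphic and antiperiodic along
$1$ and $\tau$. The two components of the Green spinor are constant multiples of
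$S$ and $\bar S$. Since $zS=1+O(z^2)$, condition (1.3) holds, and
$${\cal V}=\lim_{r\rightarrow\infty}
\Big(\int_{T_\tau\setminus\{|z|<1/r\}}|\wp-e_*|^2-\pi r^2\Big).$$

The integrand is the Jacobian of $w=\zeta(z)+e_*z$. By Legendre's relation, the
periods of $w$ are $\kappa=\eta_1+e_*$ and $\tau\kappa-2\pi i$. Apply Stokes'
formula on a period parallelogram with the small disc removed. The small circle
contributes $\pi r^2+o(1)$, because $w=1/z+O(z)$. The four sides contribute
$${\rm Im}\big(\bar\kappa(\tau\kappa-2\pi i)\big)
=|\kappa|^2\,{\rm Im}\,\tau-2\pi\,{\rm Re}\,\kappa.$$
Finally, the classical identity $\eta_1+e_*=-\vartheta''(0)/\vartheta(0)$, where
$\vartheta(z)=\sum_me^{\pi im^2\tau+2\pi imz}$, gives (1.5). \qedbox

\head{Remark 3.2:} The number (1.5) is a negative multiple of the Hessian
determinant, at the half period $\frac{1+\tau}2$, of the scalar Green function of
the torus. Lin and Wang \cite{LW} studied these critical points in connection
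with the mean field equation. We do not know whether ${\cal V}>0$ is necessary
for attainment on every $T_\tau$. Such a statement would parallel Druet's theorem
\cite{Dr} on the Brezis--Nirenberg problem in dimension three.

\end{document}
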